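\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\newtheorem{thmintro}{Theorem}
\newtheorem*{corintro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newcommand{\D}{\mathbf D}
\newcommand{\F}{\mathbf F}
\newcommand{\Os}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Removing a tube from a $p$-adic analytic variety]{Removing a tube from a $p$-adic analytic variety.\\ A bouquet theorem and the failure of purity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth affinoid space in residue characteristic $p>0$, and let $V$ be the complement of a small tube around a closed analytic subset of codimension $c$. We prove that $V\to X$ is $(c-1)$-connected for the full \'etale homotopy type. For a generically smooth complete intersection this is exact: above $V$, the universal covering of $X$ has the profinite topology of an infinite bouquet of spheres of dimension $c-1$, and it changes at every radius. In particular, Zariski--Nagata purity fails for arbitrarily small tubes of codimension two. It also fails on some projective surfaces over $\mathbf C_p$.
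\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The starting point of this text is a question asked by J.~Poineau in \cite{Poi}: can one delete from a $p$-adic analytic space a whole neighbourhood of a closed analytic subset, and not only the subset, without altering the space? For an affinoid space $X$, functions $f_1,\dots,f_n$ on $X$ and radii $\eps=(\eps_1,\dots,\eps_n)$, put
$$V_\eps=\bigcup_{1\le j\le n}\{x\in X : |f_j(x)|\ge\eps_j\}.$$
Poineau proves that $V_\eps$ is irreducible for small $\eps$ if $X$ is. For $n=1$ he also proves that its geometric connected components change at only finitely many radii, extending a result of A.~Abbes and T.~Saito \cite{AS}. These are statements about $\pi_0$. We take up the question for the whole \'etale homotopy type, wild part included.

Throughout, $k$ is an algebraically closed field, complete for a non-trivial ultrametric absolute value, with residue characteristic $p>0$. It may have characteristic $0$ or $p$. Spaces are strictly $k$-analytic spaces in the sense of Berkovich, \emph{smooth} means quasi-smooth, and radii lie in $|k^*|$. A \emph{covering} is a finite \'etale morphism, and a \emph{local system} is a locally constant \'etale sheaf of finite abelian groups, of any order. Our first result gives a range in which the tube can be deleted safely.

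\begin{thmintro}\label{A}
Let $X$ be a smooth affinoid space of pure dimension $d$, and let $c\ge1$. Suppose that the zero locus $Z$ of $f_1,\dots,f_n$ has dimension at most $d-c$. There exists $\eta>0$ such that the following holds whenever all $\eps_j\le\eta$.
\begin{enumerate}[a)]
\item For every local system $L$ on $X$, the map $H^i(X,L)\to H^i(V_\eps,L)$ is bijective for $i<c-1$ and injective for $i=c-1$.
\item Restriction of coverings from $X$ to $V_\eps$ is fully faithful if $c\ge2$, and an equivalence if $c\ge3$.
\end{enumerate}
\end{thmintro}

The number $\eta$ does not depend on $L$ or on the covering. In homotopical terms (\emph{cf.} \cite{AM}), the inclusion is $(c-1)$-connected.

Complex geometry leads one to expect twice as much. There the complement of a small tube is a deformation retract of the complement of $Z$, whatever the radius, and its inclusion is $(2c-1)$-connected: all that is created is a linking sphere of dimension $2c-1$. Purity also holds for rigid spaces in characteristic $0$ when $c\ge2$ and only $Z$ is removed (\emph{cf.} \cite[\S2]{Han}). Our main theorem shows that tubes behave quite differently.

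Suppose that $X$ is connected. Let $\wt X$ be the projective system of its pointed connected Galois coverings $Y$, and let $\wt V_\eps$ be the system of their restrictions $Y_{V_\eps}$. Cohomology and coverings of these systems are defined by inductive limits.

\begin{thmintro}\label{B}
In Theorem~\ref{A}, suppose that $X$ is connected, that $n=c$, and that $df_1,\dots,df_c$ are independent at some point of $Z$. If $\eta$ is small enough, the following holds whenever all $\eps_j\le\eta$.
\begin{enumerate}[a)]
\item The cohomology with finite coefficients and the coverings of $\wt V_\eps$ are those of a projective system of finite complexes of dimension at most $c-1$. If $c\ge3$, then $\wt V_\eps$ is simply connected.
\item For every prime $\ell$, including $p$, the reduced cohomology of $\wt V_\eps$ with coefficients in $\F_\ell$ is zero outside degree $c-1$, and has infinite dimension in degree $c-1$.
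\item If $\eps'\neq\eps$ and $\eps'_j\le\eps_j$ for all $j$, then $V_\eps\to V_{\eps'}$ is not an \'etale homotopy equivalence: it fails to induce an isomorphism on the cohomology of some local system defined on $X$.
\end{enumerate}
\end{thmintro}

Thus the linking sphere of dimension $2c-1$ is replaced by infinitely many spheres of dimension $c-1$, and every radius is critical. For $c=1$, no radius works in Poineau's theorem for all coverings of $X$ at once. The case $c=2$ reads as follows.

\begin{corintro}
If $c=2$, then $V_\eps$ is a $K(\pi,1)$ and there is an exact sequence
$$1\to N\to\pi_1(V_\eps)\to\pi_1(X)\to1,$$
in which $N$ is a projective profinite group and $H^1(N,\F_\ell)$ is infinite for every prime $\ell$. In particular, however small the tube, $V_\eps$ has coverings that do not extend to $X$.
\end{corintro}

The mechanism is already visible on the bidisc. A closed annulus can be made a covering of the unit disc in such a way that the preimage of a given small open disc separates its two ends. Above the complement of a small open bidisc, the product of two such annuli consists of four pieces arranged in a cycle. The cyclic coverings of this cycle do not extend. The same phenomenon occurs on projective varieties.

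\begin{thmintro}\label{C}
Let $k=\mathbf C_p$, and let $C_1$, $C_2$ be Mumford curves of genus at least $2$ defined over $\overline{\mathbf Q}_p$. For $i=1,2$, let $D_i$ be a residue class of a closed disc in $C_i$, of arbitrarily small radius. Then the map
$$\pi_1\bigl((C_1\times C_2)\setminus(D_1\times D_2)\bigr)\to\pi_1(C_1\times C_2)$$
is surjective but not injective.
\end{thmintro}

Let us situate these statements. For the underlying topological spaces, in the algebraic case, E.~Hrushovski and F.~Loeser \cite{HL} showed that the homotopy type changes at only finitely many radii. The tubular neighbourhood theorems of R.~Huber \cite{Hub98} and K.~Ito \cite{Ito} concern coefficients of order prime to $p$, either fixed or constant. X.~Shao \cite{Shao} obtains pro-isomorphisms for $\Os^+/p^m$. Theorem~\ref{B} shows that no single radius can give such comparisons for all local systems.

For the complement of a residue class in a polydisc of dimension at least $3$, part b) of Theorem~\ref{A} is due to L.~Fargues \cite[\S7]{Far}, using a theorem of W.~L\"utkebohmert. The corollary shows that his statement is false in dimension $2$. Part a) of Theorem~\ref{A} is close to Gabber's theorem on the perversity of nearby cycles and, at $p$, to results of B.~Bhatt \cite{Bh} and B.~Zavyalov \cite{Zav}; we give a direct proof. We owe two things to P.~Achinger \cite{Ach}: the theorem that affinoid spaces are $K(\pi,1)$, and the device of perturbing a $p$-power map to make it \'etale, which goes back to Abhyankar, Katz and Kedlaya. To our knowledge, Theorems~\ref{B} and~\ref{C} are new.

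We do not settle the larger question of whether the full fundamental group of a proper rigid space is finitely generated (for the tame quotient, see \cite{AHLS}). Theorem~\ref{C} only shows that one cannot study it by discarding small tubes of codimension two without changing the group.

The proof has four steps, which occupy the first four sections. We first collect some formal properties of pairs. We then treat the polydisc. In the third section we bring a neighbourhood of $Z$ back to that case, by a covering whose reduction we control. In the fourth we show that the coverings of $X$ eliminate all the \'etale topology of its rational domains, which leaves only a nerve. The fifth section assembles Theorems~\ref{A} and~\ref{B}, and the last one proves Theorem~\ref{C}.

\section{Connectivity of a pair}

In this section, $X$ is a compact analytic space and $V$ is a compact analytic domain of $X$. We write
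$$H^i(X,V;L)=H^i_c(X\setminus V,L).$$
These groups fit into the usual long exact sequence with the cohomology of $X$ and of $V$. Coverings and cohomology satisfy descent for finite covers by compact analytic domains, and they agree with those of the associated adic spaces (\emph{cf.} \cite{Ber} and \cite[\S8.3]{Hub}).

\begin{defi}
The pair $(X,V)$ is \textbf{$(c-1)$-connected} if
\begin{enumerate}[a)]
\item $H^i(X,V;L)=0$ for $i<c$ and every local system $L$ on $X$;
\item when $c\ge3$, every covering of $V$ extends to a covering of $X$.
\end{enumerate}
\end{defi}

\begin{lem}\label{formal}
Suppose that condition a) holds, and let $\pi:Y\to X$ be a covering.
\begin{enumerate}[1)]
\item If $c\ge2$, restriction of coverings from $X$ to $V$ is fully faithful.
\item If $\pi$ is surjective, then $H^c(X,V;L)\to H^c(Y,Y_V;L)$ is injective.
\item The pair $(Y,Y_V)$ satisfies a). It satisfies b) if $(X,V)$ does.
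\end{enumerate}
\end{lem}

\begin{proof}
For $c\ge2$, condition a) applied to $\pi_*\F_2$ shows that $Y$ and $Y_V$ have the same open and closed subsets. A morphism $Y_1\to Y_2$ of coverings is an open and closed subset of $Y_1\times_XY_2$ of degree one over $Y_1$, whence 1).

The cokernel of $L\to\pi_*\pi^*L$ is a local system, so its relative cohomology vanishes in degree $c-1$. This gives 2).

The first part of 3) follows by applying $\pi_*$. For the second, a covering of $Y_V$ extends as a covering of $X$, and its map to $Y_V$ extends by 1).
\end{proof}

\begin{lem}\label{local}
Let $(X_a)$ be a finite cover of $X$ by compact analytic domains. If $(X',X'\cap V)$ is $(c-1)$-connected for every intersection $X'$ of some of the $X_a$, then so is $(X,V)$. In particular, if $X=X'\cup V$ and $(X',X'\cap V)$ is $(c-1)$-connected, then so is $(X,V)$.
\end{lem}

\begin{proof}
Condition a) follows from the Mayer--Vietoris spectral sequence. For b), the local extensions glue by Lemma~\ref{formal}, 1).
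\end{proof}

Finally, suppose that $X$ is connected. There is a Hochschild--Serre spectral sequence
$$H^a\bigl(\pi_1(X),H^b(\wt X,\wt V;L)\bigr)\Longrightarrow H^{a+b}(X,V;L).$$
So condition a) is equivalent to the vanishing of $H^i(\wt X,\wt V;\F_\ell)$ for $i<c$ and all primes $\ell$.

\section{The case of the polydisc}

Let $\D$ be the closed unit disc, and let $1\le c\le d$. In $\D^d$, with coordinates $t_1,\dots,t_d$, put
$$U_j=\{|t_j|=1\},\qquad S=U_1\cup\dots\cup U_c.$$
The augmented \v Cech complex of $\Os$ for this cover of $S$, with $\Os(\D^d)$ in degree $0$, is
$$\mathcal C=\widehat{\bigotimes}_{j\le c}\bigl[k\langle t_j\rangle\to k\langle t_j^{\pm1}\rangle\bigr]\ \widehat\otimes\ k\langle t_{c+1},\dots,t_d\rangle.$$
Each bracket is a split injection, so $\mathcal C$ is exact in degrees $<c$. It remains so after tensoring with a finite projective $\Os(\D^d)$-module. The same is true if $\D^{d-c}$ is replaced by any affinoid space.

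The following lemma will allow us to work in characteristic $p$.

\begin{lem}\label{tilt}
If $k$ has characteristic $0$, the groups $H^i(\wt{\D}^d,\wt S;\F_\ell)$ are the same over $k$ and over its tilt $k^\flat$.
\end{lem}

\begin{proof}
Choose $\varpi\in k$ with $|p|<|\varpi|<1$. The map $t\mapsto t^p+\varpi t$ is a covering $\D\to\D$. Iterating it in each variable gives a tower of coverings of $\D^d$. Let $R^\circ$ be the completed inductive limit of the rings $k^\circ\langle t_1,\dots,t_d\rangle$ along this tower. It is flat over $k^\circ$, and
$$R^\circ/\varpi=(k^\circ/\varpi)[t_1^{1/p^\infty},\dots,t_d^{1/p^\infty}].$$
By \cite[5.2]{Sch}, the ring $R^\circ[1/\varpi]$ is perfectoid, and its tilt is the completed perfection of $k^\flat\langle t_1,\dots,t_d\rangle$. The domains $\{|t_j|=1\}$ correspond to each other, since they are defined modulo $\varpi$.

Tilting and perfection preserve \'etale sites. Coverings and cohomology at the top of the tower are the inductive limits of those at finite level (\cite[7.5, 7.12, 7.17]{Sch}). Passing to the limit over all connected coverings gives the lemma.
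\end{proof}

\begin{prop}\label{shell}
The pair $(\D^d,S)$ is $(c-1)$-connected.
\end{prop}

\begin{proof}
For condition a), we may suppose that $L$ is killed by a prime $\ell$.

Suppose first that $\ell\ne p$. The complement of $S$ is $B\times\D^{d-c}$, where $B$ is the open unit polydisc of dimension $c$. By the Leray spectral sequence and base change \cite[5.3.1]{Ber}, it is enough to show that $H^i_c(B_K,L)=0$ for $i<c$, where $K$ is any complete algebraically closed extension of $k$. This group is the inductive limit of the groups $H^i_c(B(r),L)$ over the open polydiscs of radius $r<1$. By Poincar\'e duality \cite[7.3.1]{Ber}, the transition map for $r<r'$ is dual to the restriction
$$H^{2c-i}(B(r'),L^\vee(c))\to H^{2c-i}(B(r),L^\vee(c)).$$
This factors through the cohomology of a closed polydisc. Now a local system of order prime to $p$ on an affinoid space of dimension $c$ has no cohomology above degree $c$ (\cite[7.3]{BM} with \cite[\S3.2]{Hub}). The transition maps are therefore zero for $i<c$.

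Suppose now that $\ell=p$. By Lemma~\ref{tilt}, we may assume that $k$ has characteristic $p$. The vector bundle $E=L\otimes_{\F_p}\Os$ fits into the Artin--Schreier sequence
$$0\to L\to E\xrightarrow{\varphi-1}E\to0.$$
Its relative cohomology is computed by $E(\D^d)\otimes\mathcal C$. Hence $H^i(\D^d,S;L)=0$ for $i<c$, and
\begin{equation}\label{AS}
H^c(\D^d,S;L)=\ker\bigl(\varphi-1\mid H^c(\D^d,S;E)\bigr).
\end{equation}

We turn to b), so $c\ge3$. For $d=c$ we recall Fargues's argument. L\"utkebohmert's theorem (\emph{cf.} \cite[th\'eor\`eme 7.15]{Far}) states that, over any complete ultrametric field, a vector bundle on $S$ extends to a coherent sheaf on $\D^c$. Apply it to the algebra $\mathcal B$ of a covering of $S$, and let $M$ be the double dual of the extension. It is the kernel of a map between free modules, and $\Os(S)=\Os(\D^c)$, so $M=\mathcal B(S)$. Thus $M$ is a finite reflexive algebra. Its non-\'etale locus is a closed analytic subset disjoint from $S$, and is therefore finite. Hence $M$ is normal, and it is \'etale by Zariski--Nagata purity.

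For $d>c$, write $S=S_0\times P$ with $P=\D^{d-c}$. Take a covering of $S$ and a geometric point of $P$, with complete algebraically closed field $K$. The covering induced on $(S_0)_K$ extends to $\D^c_K$. For an affinoid space $U$, the category of coverings of $U_K$ is the inductive limit of those of $U\times P'$, where $P'$ runs through the affinoid \'etale neighbourhoods of the point (\cite[7.5]{Sch}). Apply this to $\D^c$, to the $U_j$ and to their intersections. We find that the covering extends to $\D^c\times P'$ for some $P'$. Over any affinoid base, restriction to $S_0$ is fully faithful, because $\mathcal C$ is exact in degrees $0$ and $1$. The local extensions therefore descend to $\D^c\times P$.
\end{proof}

The next group, on the other hand, is as large as it can be.

\begin{prop}\label{large}
Let $d=c$, and let $\ell$ be any prime. As $Y$ runs through the connected coverings of $\D^c$, the dimension of $H^c(Y,Y_S;\F_\ell)$ is unbounded.
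\end{prop}

\begin{proof}
By Proposition~\ref{shell} and Lemma~\ref{formal}, these groups inject into their inductive limit. So the claim is that the limit has infinite dimension, and by Lemma~\ref{tilt} we may assume that $k$ has characteristic $p$.

Let $a_1,\dots,a_m\in k^\circ$ have distinct reductions, and let $0<|e|<1$. Consider the rational function
$$t=\sum_{i=1}^m\Bigl(\frac e{y-a_i}\Bigr)^p-ey.$$
At any point, at most one of its $m+1$ terms has absolute value $\ge1$. The preimage of $\D$ is therefore the connected affinoid space
$$C=\{|y|\le|e|^{-1},\ |y-a_i|\ge|e|\text{ for all }i\},$$
and the preimage $U$ of $\{|t|=1\}$ has $m+1$ connected components. As $dt/dy=-e$, the map $C\to\D$ is a covering. Put $Y=C^c$ and
$$Q=H^0(U,\F_\ell)/H^0(C,\F_\ell).$$
This is a subspace of $H^1(C,U;\F_\ell)$ of dimension $m$.

If $\ell\ne p$, the K\"unneth formula \cite[\S7.7]{Ber} embeds $Q^{\otimes c}$ in $H^c(Y,Y_S;\F_\ell)$.

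Let $\ell=p$. The map $\Os(C)\to\Os(U)$ is an isometry between Banach spaces of countable type, so it splits. Hence
$$H^c(Y,Y_S;\Os)=\bigl(\Os(U)/\Os(C)\bigr)^{\widehat\otimes c}.$$
A function on $C$ that is constant on one component of $U$ is constant. So $Q\otimes k$ injects into $\Os(U)/\Os(C)$, and $Q^{\otimes c}$ injects into $H^c(Y,Y_S;\Os)$. Its elements are fixed by $\varphi$. Formula \eqref{AS}, applied to the direct image of $\F_p$, shows that they lie in $H^c(Y,Y_S;\F_p)$.

In both cases the dimension is at least $m^c$.
\end{proof}

\section{Near the closed subset}

In this section, $X$ is a smooth affinoid space of pure dimension $d$, with canonical reduction $\bar X$. For a closed subset $W$ of $\bar X$, let $X_W$ be the preimage of $\bar X\setminus W$ in $X$. We say that $X$ \textbf{has coordinates} if $\Omega^1_X$ has a basis $dx_1,\dots,dx_d$. This property passes to affinoid domains, and $X$ always has a finite cover by affinoid domains that have coordinates.

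We shall use repeatedly that a morphism of affinoid spaces is finite if and only if its reduction is (\cite[6.3.5/1]{BGR}). The next lemma refines a construction of \cite{Ach} by keeping track of $W$.

\begin{lem}\label{noether}
Suppose that $X$ has coordinates, that $c\le d$ and that $\dim W\le d-c$. There is a covering $h:X\to\D^d$ whose reduction maps $W$ into $\{t_1=\dots=t_c=0\}$.
\end{lem}

\begin{proof}
Noether normalization gives a finite morphism $(\bar g_1,\dots,\bar g_d):\bar X\to\mathbf A^d$ such that $\bar g_1,\dots,\bar g_c$ vanish on $W$. Lift the $\bar g_i$ to power-bounded functions $g_i$, and scale the coordinates $x_i$ so that they are power-bounded. Fix $e$ with $0<|e|<1$ and put
$$h_i=g_i^q+ex_i,$$
where $q$ is a power of $p$. The reduction of $h$ is $(\bar g_i^q)$, so $h$ is finite. Moreover
$$\partial h_i/\partial x_j=e\delta_{ij}+qg_i^{q-1}\partial g_i/\partial x_j.$$
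For $q$ large, the last term has norm less than $|e|$, and $h$ is \'etale.
\end{proof}

\begin{prop}\label{tube}
If $X$ has coordinates and $\dim W\le d-c$, then $(X,X_W)$ is $(c-1)$-connected.
\end{prop}

\begin{proof}
We may suppose that $W$ is not empty, so that $c\le d$. Take $h$ as in the lemma and put $W'=\bar h^{-1}\{t_1=\dots=t_c=0\}$. Then $W\subset W'$, $\dim W'\le d-c$ and $X_{W'}=h^{-1}(S)$. By Proposition~\ref{shell} and Lemma~\ref{formal}, the pair $(X,X_{W'})$ is $(c-1)$-connected.

We prove that $H^i(X,X_W;L)=0$ by induction on $i<c$, for all $X$, $W$ and $L$ at once. Consider the exact sequence
$$H^{i-1}(X_W,X_{W'};L)\to H^i(X,X_W;L)\to H^i(X,X_{W'};L)=0.$$
The space $X_W$ is a finite union of domains $\{|g|=1\}$ with $g$ power-bounded, and their intersections have the same form. Each of these domains has coordinates, and its reduction is open in $\bar X$. Apply the induction hypothesis to each of them and to the trace of $W'$. The Mayer--Vietoris spectral sequence then shows that the left-hand group is zero. This proves a).

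Let $c\ge3$, and take a covering of $X_W$. Its restriction to $X_{W'}$ extends to a covering $Y$ of $X$. By a) and Lemma~\ref{formal}, 1), the isomorphism between the two coverings over $X_{W'}$ extends uniquely to each domain $\{|g|=1\}$ contained in $X_W$. It therefore extends to $X_W$.
\end{proof}

We now return to the functions $f_1,\dots,f_n$ of Theorem~\ref{A}, and put
$$X_\eps=\{x\in X:|f_j(x)|\le\eps_j\text{ for all }j\}.$$

\begin{prop}\label{near}
If $\dim Z\le d-c$, there exists $\eta>0$ such that $(X_\eps,X_\eps\cap V_\eps)$ is $(c-1)$-connected whenever all $\eps_j\le\eta$.
\end{prop}

\begin{proof}
By Lemma~\ref{local}, we may assume that $X$ has coordinates. The image $W_0$ of $\bar Z$ in $\bar X$ is closed, of dimension at most $d-c$. The compact set $X_{W_0}$ does not meet $Z$. So there exists $\eta>0$ such that $\max_j|f_j|>\eta$ on $X_{W_0}$. If all $\eps_j\le\eta$, the image of $\bar X_\eps$ in $\bar X$ is then contained in $W_0$.

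Write $\eps_j=|a_j|$. The functions $f_j/a_j$ define a closed immersion $X_\eps\to X\times\D^n$, so the morphism $\bar X_\eps\to\bar X\times\mathbf A^n$ is finite. The preimage $W$ of $\bar X\times\{0\}$ is finite over $W_0$, and hence has dimension at most $d-c$. Since $(X_\eps)_W=X_\eps\cap V_\eps$, Proposition~\ref{tube} applies.
\end{proof}

\section{Elimination of coverings}

In this section, $X=\mathcal M(A)$ is a connected affinoid space. It need not be smooth.

\begin{prop}\label{split}
Let $U$ be a rational domain of $X$ and let $U'\to U$ be a covering. There is a connected Galois covering $Y\to X$ such that $U'$ becomes trivial over every connected component of $Y_U$.
\end{prop}

\begin{proof}
We only use the following property of $U$: there exists $g\in A$, invertible on $U$, such that $A[1/g]$ is dense in $\Os(U)$. It passes to the connected components of $U$. We may therefore suppose that $U$ is connected and that $U'$ is connected and Galois.

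It is then enough to find a covering $Y\to X$ and a non-empty open and closed subset $Y'$ of $Y_U$ with a $U$-morphism $Y'\to U'$. Indeed, in a Galois covering that dominates $Y$, the components over $U$ are all conjugate.

\emph{Equations for $U'$.} By \cite[Tag 00U9]{St}, we can write
$$\Os(U')=\Os(U)[T_1,\dots,T_m]/(F_1,\dots,F_m),$$
with invertible Jacobian determinant. After scaling, $|T_i|<1$ on $U'$. We regard $U'$ as a closed subspace of $U\times\D^m$. The domains $N_\gamma=\{|F_i|\le\gamma\text{ for all }i\}$ form a basis of neighbourhoods of it.

The pullback of the covering $U'\to U$ to $U\times\D^m$ has a tautological section over $U'$. By Hensel's lemma, this section extends to a neighbourhood. Fix $\gamma>0$ so small that there is a $U$-morphism $N_\gamma\to U'$, and that $|T_i|<1$ on $N_\gamma$.

Fix also a point $(u,\tau)\in U'(k)$, and let $J$ be the Jacobian matrix of $F$ there. Choose $b\in k^*$ with $|b|<1$ such that
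$$\|J^{-1}F(u,T)-(T-\tau)\|<|b|\quad\text{on}\quad\{\|T-\tau\|\le|b|\}.$$
Finally, choose $\theta\in(0,\gamma]$ with $\theta\|J^{-1}\|<|b|$.

\emph{Construction of $Y$.} Approximate the coefficients of the $F_i$ in $A[1/g]$, clear denominators, and add a small term of high degree. This gives integers $s\ge0$ and $N\ge2$, an element $\delta\in k^*$ with $|\delta|\le1$, and polynomials
$$H_i=\delta T_i^N+(\text{terms of total degree}<N)\in A[T]$$
such that $|g^{-s}H_i-F_i|\le\theta$ on $U\times\D^m$. Choose $e\in k^*$ with $|e|\le1$ and $|eg^{-s}|\le\theta$ on $U$. For a power $q$ of $p$, let $Y$ be defined over $X$ by the equations
$$G_i(y)=H_i(y_1^q,\dots,y_m^q)+ey_i=0\qquad(1\le i\le m).$$
The leading form of $G_i$ is $\delta y_i^{Nq}$, so $Y$ is finite and free over $X$.

Let $M\ge1$ bound the coefficients of the $H_i$ on $X$. At a point of $Y$, consider the equation $G_i=0$ for an index $i$ at which $|y_i|$ is largest. It gives $|y_i|^q\le M/|\delta|$, a bound that does not depend on $q$. Therefore, in
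$$\partial G_i/\partial y_j=e\delta_{ij}+qy_j^{q-1}(\partial_jH_i)(y^q),$$
the last term has absolute value at most $|q|M(M/|\delta|)^N$. We take $q$ so large that this is less than $|e|$. Then $Y\to X$ is a covering.

\emph{The subset $Y'$.} Let $Y'$ be the closed subset of $Y_U$ where all $|y_i|\le1$. On $Y'$ we have $|F_i(y^q)|\le\theta$. Thus $y\mapsto y^q$ maps $Y'$ into $N_\gamma$, which gives a $U$-morphism $Y'\to U'$. It also shows that $|y_i|<1$ on $Y'$, so $Y'$ is open.

It remains to see that $Y'$ is not empty. On the affinoid domain $\{\|y^q-\tau\|\le|b|\}$ of $\D^m$, consider the two maps
$$b^{-1}(y^q-\tau)\qquad\text{and}\qquad b^{-1}J^{-1}g(u)^{-s}G(u,y).$$
By our choices, they are maps to $\D^m$ with the same reduction. The first is finite, hence so is the second. For reasons of dimension the second is surjective, and so it has a zero.
\end{proof}

By a theorem of Achinger \cite[\S6]{Ach}, a connected affinoid space over $k$ is a $K(\pi,1)$, whether $k$ has characteristic $0$ or $p$. This means that every class of positive degree in the cohomology of a local system is killed by a surjective covering. Combining it with Proposition~\ref{split}, applied to the coverings of $X$, we obtain the following.

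\begin{cor}\label{acyclic}
Let $U$ be a rational domain of $X$. Every covering of $Y_U$ becomes trivial over the components of $Y'_U$ for some $Y'\to Y$ in $\wt X$. Moreover $H^i(\wt U,L)=0$ for $i>0$ and every local system $L$ on $\wt U$.\qed
\end{cor}

Let $U_1,\dots,U_c$ be rational domains of $X$, with union $V$, and put $U_I=\bigcap_{j\in I}U_j$. For a covering $Y$ of $X$, let $\Delta_Y$ be the finite complex that has one simplex of dimension $|I|-1$ for each connected component of $Y_{U_I}$, with face maps given by inclusions. Its dimension is at most $c-1$.

\begin{prop}\label{nerve}
Every covering of $\wt V$ comes from a finite covering of some $\Delta_Y$. For every finite abelian group $\Lambda$,
$$H^i(\wt V,\Lambda)=\varinjlim_YH^i(\Delta_Y,\Lambda).$$
For every local system $L$ on $\wt V$, we have $H^i(\wt V,L)=0$ for $i\ge c$.
\end{prop}

\begin{proof}
By the corollary, we may enlarge $Y$ so that a given covering of $Y_V$ is trivial over the components of each $Y_{U_j}$. It is then described by locally constant gluing bijections satisfying the cocycle condition, that is, by a finite covering of $\Delta_Y$.

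Next, pass to the limit over $Y$ in the spectral sequences
$$E_1^{a,b}=\bigoplus_{|I|=a+1}H^b(Y_{U_I},L)\Longrightarrow H^{a+b}(Y_V,L).$$
By the corollary, only the row $b=0$ remains, and it lies in degrees $a\le c-1$. For $L=\Lambda$, this row is the limit of the cochain complexes of the $\Delta_Y$.
\end{proof}

\section{Proof of the announced theorems}

Theorem~\ref{A} is now immediate. Since $X=X_\eps\cup V_\eps$, Proposition~\ref{near} and Lemma~\ref{local} show that $(X,V_\eps)$ is $(c-1)$-connected, and Lemma~\ref{formal} gives full faithfulness.

We pass to Theorem~\ref{B}. After multiplying the $f_j$ by a constant, we may regard $f=(f_1,\dots,f_c)$ as a map $X\to\D^c$. It is a submersion at some rigid point of $Z$, so it has a section $\sigma$ on a polydisc around $0$. Choose $\eta\le1$ as in Proposition~\ref{near}, and so small that $\sigma$ is defined on the closed polydisc of radius $\eta$. Write $V=V_\eps$.

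The domain $V$ is the union of the $c$ rational domains $\{|f_j|\ge\eps_j\}$. So the first assertion of a) is Proposition~\ref{nerve}. For $c\ge3$, every covering of $Y_V$ extends to $Y$, by Theorem~\ref{A} and Lemma~\ref{formal}. It is therefore trivial on $\wt V$, which completes a).

By Corollary~\ref{acyclic} with $U=X$, the reduced cohomology of $\wt X$ is zero. The reduced cohomology of $\wt V$ in degree $i$ is thus $H^{i+1}(\wt X,\wt V;\F_\ell)$. It vanishes for $i<c-1$ by Theorem~\ref{A}, and for $i>c-1$ by Proposition~\ref{nerve}. The following lemma completes b).

\begin{lem}
For every prime $\ell$, the space $H^c(\wt X,\wt V;\F_\ell)$ has infinite dimension.
\end{lem}

\begin{proof}
Identify $P=\{|t_j|\le\eps_j\text{ for all }j\}$ with the unit polydisc, and let $S\subset P$ be as in Section~2. The map $f:X_\eps\to P$ has the section $\sigma$, and $f^{-1}(S)=X_\eps\cap V$.

Let $P'\to P$ be a connected covering. Let $X'$ be the connected component of $X_\eps\times_PP'$ that contains the image of the induced section. Because of this section, the map
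$$H^c(P',P'_S;\F_\ell)\to H^c(X',X'_V;\F_\ell)$$
is injective.

By Proposition~\ref{split}, there is a covering $Y$ in $\wt X$ such that some connected component $Y'$ of $Y_{X_\eps}$ maps onto $X'$. By Proposition~\ref{near} and Lemma~\ref{formal}, the group $H^c(X',X'_V;\F_\ell)$ injects into $H^c(Y',Y'_V;\F_\ell)$. By excision, the latter is a direct summand of $H^c(Y,Y_V;\F_\ell)$. This group in turn injects into $H^c(\wt X,\wt V;\F_\ell)$, again by Lemma~\ref{formal}. We conclude by Proposition~\ref{large}.
\end{proof}

For c) we need the annuli mentioned in the introduction.

\begin{lem}\label{annulus}
Let $q$ be a power of $p$, and let $e\in k$ satisfy $|q|<|e|<1$. Put $\rho=|e|^{q/(q+1)}$. The function $t=y^{-q}-ey$ makes the annulus $C=\{1\le|y|\le|e|^{-1}\}$ a covering of $\D$. The preimage of $\{|t|<r\}$ is an open annulus if $\rho<r\le1$, and a disjoint union of open discs if $r\le\rho$.
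\end{lem}

\begin{proof}
We have $|t|=\max(|y|^{-q},|ey|)$ unless the two terms have the same absolute value, in which case that value is $\rho$. So the preimage of $\D$ is $C$. For $r>\rho$, the preimage of $\{|t|<r\}$ is $\{r^{-1/q}<|y|<r/|e|\}$. On $C$, the derivative $-qy^{-q-1}-e$ has absolute value $|e|$, so the map is \'etale.

Finally, put $y=\lambda w$ with $\lambda^{q+1}=e^{-1}$. Then $t=\lambda^{-q}(w^{-q}-w)$ and $|\lambda^{-q}|=\rho$. The reduction of $w^{-q}-w$ has $q+1$ simple zeros, so the covering is trivial over $\{|t|<\rho\}$.
\end{proof}

Let $\eps'$ be as in c), say with $\eps'_1<\eps_1$. Choose elements $e_j\in k^*$ with $|e_j|<\eps_j$ and $|e_1|>\eps'_1$. For $q$ large, the lemma gives coverings $C_j\to\D$ with $\rho_j<\eps_j$ for all $j$, and with $\rho_1>\eps'_1$. Put
$$C=C_1\times\dots\times C_c,\qquad Y=X\times_{\D^c}C.$$
Let $O$ and $O'$ be the preimages in $C$ of the open polydiscs of radii $\eps$ and $\eps'$. Then $O$ is a product of open annuli, whereas the first factor of $O'$ is a disjoint union of open discs. For $\ell\ne p$, the K\"unneth formula gives
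$$H^c_c(O,\F_\ell)=\F_\ell,\qquad H^c_c(O',\F_\ell)=0.$$
Pulling back along $\sigma$ yields a commutative square
$$\begin{array}{ccc}
H^c(Y,Y_{V_{\eps'}};\F_\ell)&\longrightarrow&H^c(Y,Y_{V_\eps};\F_\ell)\\
\downarrow&&\downarrow\\
H^c_c(O',\F_\ell)&\longrightarrow&H^c_c(O,\F_\ell).
\end{array}$$
The right-hand arrow is surjective, since $\sigma$ is a section of $f$. The top arrow is therefore not surjective. Hence $H^*(Y_{V_{\eps'}},\F_\ell)\to H^*(Y_{V_\eps},\F_\ell)$ is not an isomorphism. Taking the direct image of $\F_\ell$ from $Y$ to $X$ proves c), and with it Theorem~\ref{B}.

Let us deduce the corollary. For $c=2$, every $Y_V$ is connected. So $\pi_1(V)\to\pi_1(X)$ is surjective, and its kernel $N$ is the fundamental group of $\wt V$. By Proposition~\ref{nerve}, every class of degree at least $2$ in the cohomology of a local system on $V$ is killed by a covering. The same is always true in degree $1$, so $V$ is a $K(\pi,1)$. It follows that $H^i(N,L)=H^i(\wt V,L)$ for every finite $N$-module $L$. This vanishes for $i\ge2$, so $N$ is projective. Finally, $H^1(N,\F_\ell)$ is infinite by Theorem~\ref{B}, b).

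\section{Projective surfaces}

In this section $k=\mathbf C_p$, and $\ell$ is a prime different from $p$. Proposition~\ref{split} is not available on a projective space, and we replace it by resolution of non-singularities.

E.~Lepage \cite{Lep} proved the following for a Mumford curve $C$ of genus at least $2$ over $\overline{\mathbf Q}_p$. As $Y$ runs through the coverings of $C$, the images of the vertices of the stable skeleton of $Y$ are dense in $C$.

\begin{lem}\label{curve}
Let $D$ be a residue class of a closed disc in such a curve $C$, and put $E=C\setminus D$. There are a connected covering $Y\to C$ and a non-zero class in $H^1(Y,Y_E;\F_\ell)$ whose image in $H^1(Y,\F_\ell)$ is zero.
\end{lem}

\begin{proof}
Choose a connected covering $Y$ whose stable skeleton has a vertex above $D$. The component $\Omega$ of $Y_D$ that contains this vertex is not an open disc. It is isomorphic to the complement of $m\ge1$ closed discs in a smooth projective curve of some genus $g$. Hence
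$$\dim H^1_c(\Omega,\F_\ell)=2g+m-1>0,$$
and $H^1(Y,Y_E;\F_\ell)$ contains a non-zero class. Its image in $H^1(Y,\F_\ell)$ is killed by a further connected covering. The class itself survives there by Lemma~\ref{formal}, 2), because the pair $(Y,Y_E)$ is $0$-connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Put $X=C_1\times C_2$ and $V=X\setminus(D_1\times D_2)$. The deleted set is a residue class of a closed bidisc. By Proposition~\ref{shell} and Lemma~\ref{local}, the pair $(X,V)$ is $1$-connected. So restriction of coverings is fully faithful, and $\pi_1(V)\to\pi_1(X)$ is surjective.

For $i=1,2$, let $Y_i\to C_i$ and $\xi_i$ be the covering and the class given by Lemma~\ref{curve}. Put $Y=Y_1\times Y_2$. By the K\"unneth formula, $\xi_1\times\xi_2$ is non-zero in $H^2(Y,Y_V;\F_\ell)$, and its image in $H^2(Y,\F_\ell)$ is zero. It is therefore the boundary of a class in $H^1(Y_V,\F_\ell)$ that does not come from $Y$.

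View the corresponding torsor as a covering of $V$. If it extended to $X$, full faithfulness would extend its map to $Y_V$ and its $\F_\ell$-action as well, and the class would come from $Y$. So it does not extend, and $\pi_1(V)\to\pi_1(X)$ is not injective.
\end{proof}

The hypothesis that the curves are Mumford curves was used only to quote Lepage's theorem. That theorem was extended to all hyperbolic curves over $\overline{\mathbf Q}_p$ in the preprint \cite{MT}. For small discs, Lemma~\ref{curve} also follows directly from the coverings with a trivial exterior sheet constructed in the preprint \cite{OAI}. Granting either of these results, Theorem~\ref{C} holds, for small discs, for any two smooth projective curves of genus at least $2$ over $\overline{\mathbf Q}_p$.

\end{document}
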